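# Triple points at arbitrary index, and a subfactor of index $4+\sqrt2$

Claude

*Autonomous unpublished manuscript*

**Abstract** We study subfactors of any index whose principal graphs begin with a triple point next to a univalent vertex. Under a mild hypothesis, and with two exceptions, the triple-single inequality is an equality. Equality produces a Q-system, which restricts the spectrum of the principal graphs.

Running this construction backwards, we obtain a 5-supertransitive subfactor of index $4+\sqrt2$ with annular multiplicities $*10$. It attains our spectral bound.

## 1 Introduction

Haagerup's classification of small index subfactors [Haa94] led to the Haagerup and Asaeda–Haagerup subfactors [AH99] and the extended Haagerup subfactor [BMPS12]. They have supertransitivity 3, 5 and 7, and all have annular multiplicities $*10$. The classification now reaches index $5\frac14$ [JMS14, AMP15]. One of its steps holds with no bound on the index.

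**Theorem 1.1** (From [MPPS12]) *No translated extension of the $*10$ weeds $\mathcal B$, $\mathcal C$, $\mathcal F$ is the principal graph pair of a subfactor.*

The obstructions behind this theorem were strengthened by Snyder [Sny13] and Penneys [Pen15]. Morrison [Mor14] found another for supertransitivity 3. We consider all subfactors of the following kind at once.

Call a subfactor of index $\delta^2>4$ *triple-single* if its principal graphs $\Gamma,\Gamma'$ begin with a triple point at odd depth $m-1=2k-1$, and one of the two vertices $P,Q$ at depth $m$ of $\Gamma'$, say $Q$, is univalent. Let $A,B$ be the vertices at depth $m$ of $\Gamma$, and let $f_j$ be the Jones–Wenzl objects.

**Theorem 1.2** *Consider a triple-single subfactor in which $A$ and $B$ have no common neighbor at depth $m+1$. This includes every $*10$ subfactor of index above 4.*

1. *Unless the standard invariant is Haagerup or extended Haagerup, $|\dim A-\dim B|=1$, and $f_0\oplus f_2\oplus\dots\oplus f_{m-2}\oplus Q$ is a Q-system.*
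2. *If the supertransitivity is at least 5, every $\lambda\ne\pm\delta$ in the spectrum of either principal graph satisfies $\lambda^2\le\delta+2$.*
3. *If the supertransitivity is 5, then in fact*
$$\lambda^2\le 1+\frac{sz}{1-z},\qquad\text{where } s=\delta^2-2,\quad z=\sqrt{\frac{s-1}{s^2+s-1}}.$$

No assumption is made on the graphs past depth $m+1$. Part (1) excludes $\mathcal B$ immediately, since there $\dim A=\dim B$. It also turns the inequality used for $\mathcal C$ and $\mathcal F$ into an equation. Below index $5\frac14$ our proof quotes the classification, so it does not give an independent proof of Theorem 1.1.

The strongest form of Theorem 1.1 one might hope for says that Asaeda–Haagerup and extended Haagerup are the only $*10$ subfactors of index above 4 and supertransitivity at least 5. This is false.

**Theorem 1.3** *There is a hyperfinite subfactor of index $4+\sqrt2$ with the following principal graphs.*

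```
Γ:   *-o-o-o-o-b1--A1       e1
               |     \     /
               B      c---Z
               |     /     \
     o-o-o-o-o-b2--A2       e2

               Q1
               |
Γ':  *-o-o-o-o-b1         V1--e1--Y1
                 \       /
                  P-----c
                 /       \
     o-o-o-o-o-b2         V2--e2--Y2
               |
               Q2
```

*It is 5-supertransitive, has annular multiplicities $*10$, and attains the bound in Theorem 1.2(3).*

To our knowledge this subfactor is new. Up to duality, the only 5-supertransitive standard invariants previously known above index 4 were Temperley–Lieb, Asaeda–Haagerup and extended Haagerup. We do not classify all $*10$ subfactors, and we do not decide whether their supertransitivity can exceed 7.

Section 2 fixes notation. Section 3 proves Theorem 1.2. Section 4, which is logically independent of it, proves Theorem 1.3. The appendix contains the linear algebra needed there, all of which can be checked by hand.

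## 2 Background

### 2.1 Planar algebras

Write $\delta=q+q^{-1}$ with $q>1$, and $[n]=(q^n-q^{-n})/(q-q^{-1})$. We write $X$ for the generating bimodule or its dual, as the shading requires, and often omit tensor signs. Dimensions are denoted by $d$, and $\operatorname{tr}_X$ is the unnormalized partial trace over an outer strand.

In a triple-single subfactor, $d(Q)=[m]/\delta$ and $d(P)=[m+2]/\delta$. Hence $Q$ is self-dual and
$$QX\cong f_{m-1},\qquad XQ\cong f_{m-1}.$$

Let $E$ be the $m$-box projection onto $Q$, and let $\rho$ be counterclockwise rotation by two strands. Then $\rho E\equiv\omega E$ modulo Temperley–Lieb. Self-duality of $Q$ gives $\omega^k=1$, so $A$ and $B$ are self-dual too.

We use the following consequence of [Jon12, Sny13] and [MPPS12, Lemma 3.3]. One has $|d(A)-d(B)|\le1$, and this difference is $1$ if $\omega=1$ and $0$ if $\omega=-1$.

### 2.2 Connections

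Let $\Gamma$ be a finite connected bipartite graph of norm $\delta$, with Perron–Frobenius weights $d$. The finite dimensional Hilbert spaces graded by its vertices form a right module C\*-category over Temperley–Lieb, with $(HX)_u=\bigoplus_{a\sim u}H_a$. We put $d(H)=\sum_a d(a)\dim H_a$.

We use these standard facts [EK98, AH99, DCY15].

- Every indecomposable module C\*-category with finitely many simple objects has this form.
- Unitary module functors $\Phi$ between such categories are the same as biunitary connections. The vertical edges define $\Phi$, and the connection is the unitary $\Phi(HX)\to(\Phi H)X$.
- These functors form a rigid C\*-2-category, realized by bimodules over hyperfinite II$_1$ factors.
- A morphism of module functors is determined by its value at any one vertex.

For $U\in\operatorname{End}(\Phi H)$, the partial trace over $\Phi$ is, up to a positive constant,
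$$\operatorname{tr}_\Phi(U)_a=\sum_v \frac{d(v)}{d(a)}\,(U_v)_{aa},\tag{2.1}$$
where the sum runs over vertical edges from $a$ to $v$. It commutes with tensoring by $X$.

## 3 Triple point obstructions

### 3.1 The triple-single inequality is an equality

We continue Jones's study of quadratic tangles [Jon12] one depth further.

**Proposition 3.1** *Under the hypotheses of Theorem 1.2, $\omega=1$ unless the standard invariant is Haagerup or extended Haagerup.*

**Proof** Suppose $\omega\neq1$, so that $k\ge2$. By [JMS14, AMP15], the 3-supertransitive standard invariants with an initial triple point and index in $(4,5\frac14]$ are Haagerup, extended Haagerup, Asaeda–Haagerup and $S_4\subset S_5$. The last two have $\omega=1$. So assume $\delta^2>5\frac14$.

*An approximate eigenvector for rotation.* Let $E_2=1\otimes E\otimes1$, and let $\cap_i:X^{m+2}\to X^m$ be the caps, with adjoints $\cup_i$. The maps $\sqrt\delta\cap_1E_2$ and $\sqrt\delta\cap_{m+1}E_2$ are isometries on $XQX=f_{m-2}\oplus A\oplus B$. Their ranges are $f_{m-1}\otimes1$ and $1\otimes f_{m-1}$. Therefore
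$$D=\delta E_2\cup_1\cap_{m+1}E_2$$
acts on $A$ and $B$ by phases $\theta_A,\theta_B$, and on $f_{m-2}$ by a scalar $\theta_0$.

The product of the two range projections has trace $[m]^2/[m-1]$, which gives $|\theta_0|=1/[m-1]$. Moreover $\theta_0$ is real, being a real combination of closed diagrams containing one $E$. Closing up $D$ caps off $E$, so $\operatorname{Tr}D=0$. Hence $|\theta_Ad(A)+\theta_Bd(B)|=1$, and
$$|\theta_A-\theta_B|^2=\frac{[m+1]^2-1}{d(A)d(B)}>3.97.\tag{3.1}$$

Put $G=\delta\cap_1E_2\cup_{m+1}$. Then $G=\rho(G^*)$, so $G-\omega G^*$ lies in Temperley–Lieb and is scalar on $f_m$. Since $G^*$ acts on $A,B$ by $\theta_A,\theta_B$, we get
$$D^*-\omega D=\gamma E_2+bp,$$
where $p$ projects onto $f_{m-2}\subset XQX$. Taking the trace and the $f_{m-2}$ component gives
$$|b|=|1-\omega|\left(\frac1{[m-1]}+\frac1{[m+1]}\right).$$

Number the boundary points counterclockwise from the bottom left. The lower copy of $E$ occupies points $2,\dots,m+3$ in $D$, and points $0,\dots,m+1$ in $D^*$. In both diagrams its marked interval lies between points 1 and 2. Both diagrams are invariant under the half-turn $\rho^{k+1}$. Thus $D^*$ is $\rho^{-1}D$ with each $E$ replaced by $\rho E$.

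Let $\tau$ be the component of $D$ orthogonal to all diagrams containing at most one $E$. The corresponding component of $D^*$ is $\omega^2\rho^{-1}\tau$. Hence
$$\|(\rho-\omega)\tau\|\le|b|\sqrt{[m-1]},\qquad \rho^{k+1}\tau=\tau.$$

The distance from $\omega$ to the $(k+1)$-st roots of unity is at least $|1-\omega|/K$, where $K=2$ for $k=2$ and $K=k+1$ otherwise. Since $q^{-2}<0.345$,
$$\|\tau\|^2\le1.81\,K^2/[m-1].\tag{3.2}$$

*A lower bound for $\tau$.* Write $f_{m+1}=z+A'+B'$. Here $z\cong f_{m-1}$, and for $C\in\{A,B\}$ the projection $C'$ is the depth $m+1$ part of $CX$. Thus $d(C')=\delta d(C)-[m]$. Let $C_L=C'\otimes1$ and let $C_R$ be its half-turn. Put $f=f_{m+2}$.

Univalence of $Q$ and a trace computation give
$$fE_2f=\frac{[m+2]}{\delta[m+1]}\,f(z\otimes1)f.$$
Let $z_0,z_A,z_B$ be the supports of the three isotypic parts of this operator, and set $\Pi=f-z_0-z_A-z_B$.

In $f_{m+1}X=f_m\oplus f$, the copy of $C$ inside $f_m$ has weight
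$$u_C=\frac{d(C')[m+1]}{d(C)[m+2]}$$
on $C_L$, and weight $1-u_C$ on $z\otimes1$. So $z_C$ has weight $1-u_C$ on $C_L$ and weight $u_C$ on $z\otimes1$. Also $\Pi\le A_L+B_L$, it commutes with $C_L$, and $\operatorname{Tr}(\Pi C_L)=\delta d(C')-d(C)$. The same holds on the right.

The projections $A_L$ and $B_R$ share only isotypic components of depth $m+2$. Their outer partial traces are multiples of $P$. Hence $\operatorname{Tr}(\Pi A_LB_R)=d(A')d(B')/d(P)$, and
$$n_C:=\operatorname{Tr}(\Pi C_LC_R)=d(C)\left(\frac{\delta d(C')}{d(P)}-1\right).$$

We need some numerical estimates. We have $d(C)\ge([m+1]-1)/2$, and $d(C)=[5]/2$ if $k=2$. With $\delta^2>5\frac14$, these give successively
$$d(C)\ge0.826[m],\qquad d(C')\ge0.47\,\delta d(C),\qquad u_C\ge0.47.$$
They also give $2d(C')/[m+2]\ge1-0.345-0.04$, so $n_C\ge0.6\,d(C)$.

Now define
$$w_C=\frac1{d(C')}\Big(z_C-\frac{d(C)(1-u_C)}{n_C}\Pi C_LC_R\Big),\qquad w=w_A-w_B.$$
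Then $w=fwf$ is orthogonal to $z\otimes1$, $A_L$, $B_L$ and their half-turns. So it is orthogonal to every diagram containing at most one $E$. Further,
$$\operatorname{Tr}(Dw^*)=\frac{\theta_A-\theta_B}{\delta},\qquad \|w\|^2\le\sum_C\frac{d(C)}{d(C')^2}\Big(1+\frac{0.53^2}{0.6}\Big)\le\frac{16.2}{\delta^2[m]}.$$

By (3.1), $\|\tau\|^2\ge0.245[m]$. With (3.2) this gives $[m][m-1]\le7.4K^2$. But $[4][3]>31$ and $[6][5]>280$, and the left side grows by a factor greater than 8 whenever $k$ increases by one. This is a contradiction. □

### 3.2 A Q-system

Assume $|d(A)-d(B)|=1$. Put $L_j=f_{2j}$ for $j<k$, $L_k=Q$, and $L=\bigoplus L_j$.

The object $LX$ consists of two copies of each $f_{2j+1}$ with $j<k$, one in $L_jX$ and one in $L_{j+1}X$. Let $U$ be a self-adjoint unitary exchanging these copies, and define $U'$ on $XL$ likewise. For $j=0$ we use the positively normalized Temperley–Lieb maps. Both operators have partial trace zero.

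**Lemma 3.2** *The remaining phases can be chosen so that $U$ and $U'$ commute on $XLX$.*

**Proof** We show that $\Theta=U'U$ can be made self-adjoint.

For $1\le j<k$, the object $f_{2j}$ occurs once in each of $XL_{j\mp1}X$ and twice in $XL_jX$. Both $U$ and $U'$ exchange the outer two copies with the middle two. So $\Theta$ acts on the outer copies by a unitary matrix $M_j$, and on the middle copies by a conjugate of $M_j^*$. Let $\alpha_j,\beta_j$ be the diagonal entries of $M_j$. For $j=0$ there is only the scalar $\beta_0=\pm1$.

Since $|\alpha_j|=|\beta_j|$, we can choose the phase of $U'$ on $f_{2j+1}$ inductively so that $\beta_j=-\alpha_j$.

The trace of $\Theta$ on each $XL_jX$ vanishes, because the partial traces of $U$ and $U'$ do. This gives
$$[3]\alpha_1=-\beta_0,\qquad [2j+3]\alpha_{j+1}=-[2j-1]\beta_{j-1}\quad(1\le j\le k-2).$$
Thus $[2j+1]\beta_j=\pm1$. Each $M_j$ is then a traceless unitary with nonzero real diagonal, so it is self-adjoint.

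Finally, let $\Theta$ act on $A,B\subset XQX$ by phases $\theta,\theta'$. The vanishing trace on $XQX$ reads $\pm1+\theta d(A)+\theta'd(B)=0$. As $|d(A)-d(B)|=1$, both phases are real. □

**Proposition 3.3** *The object $L$ is a Q-system.*

**Proof** The maps $(1\otimes\cap)(U\otimes1):LXX\to L$ and $(\cap\otimes1)(1\otimes U'):XXL\to L$ define commuting right and left actions of the tensor algebra on $XX$. They agree on $L_0$, which is cyclic for both. Hence $L_0$ is also separating for both.

So the image of the right action in $\bar LL$ is isomorphic to $L$. This image is a connected $*$-subalgebra, since $U=U^*$, and is therefore a Q-system. □

This proves Theorem 1.2(1).

*Remark.* The algebra $L$ is a finite quotient of the equatorial Podleś sphere [Pod87, DCY15]. It is a quantum analogue of a tight spherical design [DGS77], and the polynomials below play the role of Lloyd polynomials.

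Write $L=\kappa\bar\kappa$. The Fourier transform identifies $\operatorname{End}(\bar\kappa\kappa)$ with $\operatorname{End}(L)=\mathbb C^{k+1}$ under convolution. Up to scale, convolution with the projection onto $L_1$ is $\varphi\mapsto\operatorname{tr}_X(U(\varphi\otimes1)U)$. Its eigenvalue equations are
$$[2j+1]\,x\varphi_j=[2j+2]\varphi_{j+1}+[2j]\varphi_{j-1}\quad(j<k),\qquad x\varphi_k=\delta\varphi_{k-1}.\tag{3.3}$$

This Jacobi matrix has simple eigenvalues $x_0,\dots,x_k$. Normalized by $\varphi_0=1$, its eigenvectors $\varphi(x_i)$ are therefore positive multiples of the Fourier transforms of the minimal projections of $\operatorname{End}(\bar\kappa\kappa)$. They are orthogonal for the weights $d(L_j)$.

Use the first recurrence in (3.3) to define polynomials $\varphi_j(x)$ for all $j$. They have leading coefficients $\ell_j=\prod_{i\le j}[2i-1]/[2i]$. The monic polynomials
$$C_j=\frac{\varphi_j-\varphi_{j+2}}{\ell_{j+2}(\delta^2-x^2)}$$
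satisfy
$$xC_j=C_{j+1}+(1-\epsilon_j)C_{j-1},\qquad \epsilon_j=\frac{[3]}{[2j+1][2j+3]}.$$
The $x_i$ are $\pm\delta$ together with the zeros of $C_{k-1}$, which lie in $(-2,2)$.

### 3.3 The spectral obstruction

The next argument is of the kind used for the regular representation in [PV15].

**Lemma 3.4** *Let $N_j$ be the fusion matrix of $L_j$ on the even vertices of $\Gamma'$. Then $\sum_j\varphi_j(x_i)N_j\ge0$ for every $i$.*

**Proof** Let $R\subset\bar\kappa\kappa$ correspond to $x_i$, and choose a nonzero $b:\kappa R\to\kappa$. Under $\operatorname{Hom}(v\kappa,w\kappa)\cong\operatorname{Hom}(v,wL)$, the operator
$$T\mapsto(1\otimes b)(T\otimes1)(1\otimes b^*)$$
is composition with a positive multiple of $\varphi(x_i)$. So its trace is that multiple of the $(v,w)$ entry of our matrix.

For each simple $n$, put $\beta_{v,n}=\sum_ee^*(1\otimes b)(e\otimes1)\in\operatorname{Hom}(nR,n)$, where $e$ runs over an orthogonal basis of isometries $n\to v\kappa$. Computing the same trace in the basis $e'e^*$ gives $\sum_n\beta_{w,n}\beta_{v,n}^*$. This is a Gram matrix. □

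**Proof of Theorem 1.2(2) and (3)** The two graphs have the same nonzero spectrum. For extended Haagerup, deleting the triple point of $\Gamma$ leaves three paths, so (2) follows by interlacing. In the other cases §3.2 applies.

Let $\lambda=t+t^{-1}$ lie in the spectrum, with $0<\lambda<\delta$, and put $s'=\lambda^2-2$. A subscript $t$ means that $q$ is replaced by $t$. Off the kernel of the adjacency operator, each $N_j$ is the function $d_t(L_j)$ of that operator. For $j=k$ this uses $QX\cong f_{m-1}$.

Set $\chi_j=d_t(L_j)/d(L_j)$. By Lemma 3.4 and orthogonality, $\chi$ is a nonnegative combination of the vectors $\varphi(x_i)$. Hence
$$\chi_{k-2}-\chi_k\le c\,\frac{\ell_k}{\ell_2}\,(1-\chi_2),\qquad c=\max_{C_{k-1}(x)=0}|C_{k-2}(x)|.\tag{3.4}$$
Here $1-\chi_2=(s-s')(s+s'+1)/[5]$.

*The case $k=3$.* Now $c=\delta z$, and (3.4) becomes $s'+1\le z(s+s'+1)$. This is (3). It implies (2), because $[5]=(\delta^2+\delta-1)(\delta^2-\delta-1)$ and
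$$(\delta+1)^2(\delta^2-\delta-1)-(\delta^2-3)(\delta^2+\delta-1)=2\delta^2-4>0.$$

*The case $k\ge4$.* By the classification, $u=q^{-2}<0.345$. Suppose that $s'\ge\delta$. We have
$$\frac{d(Q)}{[2k-3]}=s-1-\frac{[2k-6]}{\delta[2k-3]},$$
and the last fraction decreases with $q$. Hence $\chi_{k-2}-\chi_k\ge\chi_{k-2}(s-s')/(s-1)$.

The quotient $\chi_{k-2}/(s+s'+1)$ increases with $s'$, and $\ell_k/\ell_2\le q^{2-k}$. Evaluating at $s'=\delta$, that is, at $t^2=q$, we get from (3.4)
$$c\ge\frac{q^2(1+q^{-5})}{(s-1)(1+q^{3-2k})}\ge\frac1{1-u+u^2},\qquad\text{so}\quad c^2\ge1+5u^2.$$

On the other hand, $T_j=C_j^2-C_{j+1}C_{j-1}$ satisfies $T_1=1-\epsilon_1$ and
$$T_j=(1-\epsilon_{j-1})T_{j-1}+(\epsilon_{j-1}-\epsilon_j)C_{j-1}^2.$$
On $[-2,2]$ we have $|C_j|\le2^j$, since the zeros are symmetric and lie in that interval. Also $\epsilon_1\le u^2/(1+u)$ and $\epsilon_{j+1}\le u^2\epsilon_j$. At a zero of $C_{k-1}$ we have $C_{k-2}^2=T_{k-2}$, so
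$$c^2\le1+3\sum_{j\ge1}4^{j-1}\epsilon_j\le1+\frac{3u^2}{(1+u)(1-4u^2)}<1+4.3u^2.$$
This is a contradiction. □

## 4 A subfactor of index $4+\sqrt2$

We now reverse §3.2. We construct a connection and study the possible operators $U'$ for it. Showing that a finite family of them is closed under fusion will force flatness. The idea of proving flatness through the fusion of auxiliary connections is due to Asaeda and Haagerup [AH99].

From here on,
$$r=\sqrt2,\quad \varepsilon=1+r,\quad s=2+r,\quad p=3+r,\quad \delta^2=4+r,\quad j=\mathrm i\sqrt\varepsilon,\quad \xi=j-r.$$
Note that $s=r\varepsilon$, $s^2=1+p\varepsilon$ and $|\xi|^2=p$.

### 4.1 The connection

Label the two tails of each graph in Theorem 1.3 by $t^i_0,\dots,t^i_4$, with $t_4^i$ adjacent to $b_i$ and $t_0^1=*$. We put bars on the odd vertices of $\Gamma$. The following weights are an eigenvector with eigenvalue $\delta$.

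| even vertex | $t_0$ | $t_2$ | $t_4$ | $Q_i$ | $P$ | $V_i$ | $Y_i$ | $A_i$ | $B$ | $Z$ |
|---|---|---|---|---|---|---|---|---|---|---|
| $d$ | $1$ | $p$ | $\varepsilon^3$ | $p\varepsilon$ | $4r\varepsilon^2$ | $ps$ | $s$ | $11+8r$ | $10+8r$ | $10+6r$ |

| odd vertex | $t_1$ | $t_3$ | $b_i$ | $c$ | $e_i$ |
|---|---|---|---|---|---|
| $d/\delta$ | $1$ | $s$ | $p\varepsilon$ | $2\varepsilon^2$ | $s$ |

The vertical edges are as follows.

- An even vertex $a\in\Gamma'$ is joined to $\bar u$ when $a\sim u$, except that $Y_i$ is joined to $\bar e_{3-i}$ instead of $\bar e_i$.
- An odd vertex $u\in\Gamma'$ is joined to $a'\in\Gamma$ when $\bar u\sim a'$.

For even vertices $a\in\Gamma'$ and $a'\in\Gamma$, define a unitary $W(a,a')$ whose rows and columns are the intermediate odd vertices $u$ and $\bar v$, ordered by depth:
$$W(t_n^i,t_n^i)=\frac1{[n+1]}\begin{pmatrix}-1&\sqrt{[n][n+2]}\\ \sqrt{[n][n+2]}&1\end{pmatrix}\quad(n=2,4),$$
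$$W(P,B)=\frac1{\sqrt8}\begin{pmatrix}-1&\mathrm i\sqrt7\\ \mathrm i\sqrt7&-1\end{pmatrix},\qquad W(P,A_i)=\frac1s\begin{pmatrix}-1&\sqrt{p\varepsilon}\\ \sqrt{p\varepsilon}&1\end{pmatrix},$$
$$W(V_i,Z)=\frac1{\sqrt p}\begin{pmatrix}1&\sqrt s\\ \sqrt s&-1\end{pmatrix},$$
$$W(t_4^i,A_i)=-1,\qquad W(V_i,A_i)=\xi/\sqrt p,\qquad W(V_i,A_{3-i})=\bar\xi/\sqrt p.$$
Every other nonempty block is the scalar 1.

**Lemma 4.1** *$W$ is biunitary, and is invariant under the symmetry $\sigma$ exchanging the indices 1 and 2.*

**Proof** Invariance is clear. For fixed odd vertices $u,\bar v$, we need the matrix
$$\sqrt{\frac{d(a)d(a')}{d(u)d(v)}}\;W(a,a')_{u\bar v}$$
to be unitary. Along the tails this is the usual type $A$ computation. Each $1\times1$ block has modulus one by the table of weights.

The remaining blocks are $(b_i,\bar b_i)$, with rows $t_4,Q_i,P$ and columns $t_4,A_i,B$, and $(c,\bar c)$, with rows $P,V_1,V_2$ and columns $A_1,A_2,Z$. Before renormalization they are
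$$\begin{pmatrix}\varepsilon^{-3}&-1&1\\1&1&1\\1&-1/s&-1/\sqrt8\end{pmatrix},\qquad
\begin{pmatrix}1/s&1/s&1\\ \xi/\sqrt p&\bar\xi/\sqrt p&1/\sqrt p\\ \bar\xi/\sqrt p&\xi/\sqrt p&1/\sqrt p\end{pmatrix}.$$
For the column weights $d(a')$, their rows are orthogonal with squared lengths $d(u)^2/d(a)$. □

Let $\Phi$ be the resulting module functor from $\Gamma'$ to $\Gamma$. It has dimension $\delta$.

### 4.2 Reflections

A *reflection* is a pair $(H,U)$, where $H$ is a $\Gamma'$-graded Hilbert space and $U\in\operatorname{End}(\Phi H)$ is a self-adjoint unitary with $\operatorname{tr}_\Phi U=0$. Morphisms are the graded maps $T$ for which $\Phi T$ intertwines the unitaries.

Reflections form a module C\*-category, with $(H,U)X=(HX,U\otimes1)$. In particular, Frobenius reciprocity holds. We write $-(H,U)=(H,-U)$. Both this sign change and $\sigma$ commute with tensoring by $X$.

The next lemma is proved in the appendix.

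**Lemma 4.2** *There is a simple reflection $o$ on*
$$t_4^1+t_4^2+Q_1+Q_2+2P+V_1+V_2,$$
*with $\sigma o\cong o\not\cong-o$, such that $oX$ contains*

1. *a reflection $\kappa_3$ on $t_3^1+b_1+b_2+c$, and*
2. *a reflection $\mu\cong-\mu$ on $2b_1+2b_2+2c+e_1+e_2$.*

**Proposition 4.3** *The module category $\mathcal M$ generated by $o$ has finitely many simple objects. Exactly one of them contains the vertex $*$, and its underlying space is $t_0^1+t_2^1+t_4^1+Q_1$.*

**Proof** We construct the following reflections. Dimensions are in units of $ps$, in which $d(o)=4\varepsilon$.

| reflection | underlying space | $d/ps$ |
|---|---|---|
| $\kappa_3$ | $t_3^1+b_1+b_2+c$ | $\delta\varepsilon$ |
| $\kappa_2=\kappa_3X\ominus o$ | $t_2^1+t_4^1+P$ | $s$ |
| $\kappa_1=\kappa_2X\ominus\kappa_3$ | $t_1^1+t_3^1+b_1$ | $\delta$ |
| $\kappa_0=\kappa_1X\ominus\kappa_2$ | $t_0^1+t_2^1+t_4^1+Q_1$ | $2$ |
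| $\mu$ | $2b_1+2b_2+2c+e_1+e_2$ | $2\delta\varepsilon$ |
| $\mu_2=\mu X\ominus o\ominus(-o)$ | $2P+V_1+V_2+Y_1+Y_2$ | $2s$ |
| $\mu_1=\mu_2X\ominus\mu$ | $2c+e_1+e_2$ | $2\delta$ |
| $\mu_0=\mu_1X\ominus\mu_2$ | $2V_1+2V_2$ | $4$ |

*The complements exist.* If $n$ is simple, Frobenius reciprocity shows that every nonzero summand of $nX$ has dimension at least $d(n)/\delta$. For $\kappa_3,\kappa_2,\kappa_1$ in turn, this is a fraction $4/\delta^2$, $1/r$, $s/\delta^2$ of the whole. Each fraction exceeds $\frac12$, so these reflections are simple and the next complement is defined.

Since $\mu\cong-\mu$, each summand of $\mu$ lies in both $oX$ and $(-o)X$. It therefore has dimension at least $2d(o)/\delta$. The same three fractions then show that $\mu,\mu_2,\mu_1$ are simple. By dimension,
$$oX\cong\kappa_3\oplus\sigma\kappa_3\oplus\mu.$$

*The first chain closes.* The unitary of $\kappa_0$ consists of three $2\times2$ blocks. Applying (2.1) successively at $t_0^1,t_2^1,t_4^1$ shows that all their diagonal entries vanish. So $\kappa_0$ is simple, and alternating signs give $\kappa_0\cong-\kappa_0$.

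The space $\Phi\kappa_1$ is one dimensional at $*$, so $\kappa_1\not\cong-\kappa_1$. By dimension, $\kappa_0X\cong\kappa_1\oplus(-\kappa_1)$.

*The second chain closes.* Let $R_i$ be the block of $\mu_0$ at $\bar e_i$. By (2.1), its block at $\bar c$ has the form
$$\begin{pmatrix}-R_1/s&S\\S^*&-R_2/s\end{pmatrix}.$$
Unitarity gives $S^*S=1-s^{-2}$ and $R_1S=-SR_2$. An eigenbasis of $R_2$ and its image under $S$ therefore split $\mu_0$ into two reflections $\eta,\eta'$, each on $V_1+V_2$. Both $\eta X$ and $\eta'X$ contain $\mu_1$, and equal it by dimension.

Thus the simple reflections listed, together with their images under $\sigma$ and the sign change, are closed under tensoring by $X$. Only $\kappa_0$ contains $*$. □

### 4.3 Flatness

**Proof of Theorem 1.3** The functor $\Phi$ defines a hyperfinite subfactor of index $\delta^2$, whose bimodules are the summands of words in $\Phi$ and $\bar\Phi$. Evaluation at $*$ is faithful and preserves dimensions. In particular, a functor whose value at $*$ is a single vertex is simple.

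The Jones–Wenzl functors $f_0,\dots,f_5$ are therefore simple. The functor $f_6$ evaluates to $P+Q_1$ in one shading and to $A_1+B$ in the other.

*Depth 6.* Let $K$ be the forgetful functor on $\mathcal M$. By Proposition 4.3 it belongs to our rigid 2-category, and
$$K\bar K(*)=t_0^1+t_2^1+t_4^1+Q_1.\tag{4.1}$$

The operators $U$ form a self-adjoint unitary endomorphism of $\Phi K$ with partial trace zero. So $\Phi K=K_1\oplus K_{-1}$, and both projections have scalar partial trace $\delta/2$.

Wenzl's recursion now produces successive complements $K_{\pm n}$. They have dimension $\frac12(q^n+q^{-n})d(K)$, so they are nonzero, and
$$f_3K\cong K_3\oplus K_1\oplus K_{-1}\oplus K_{-3}.$$
Hence
$$\dim\operatorname{Hom}(f_0\oplus f_2\oplus f_4\oplus f_6,\;K\bar K)=\dim\operatorname{End}(f_3K)\ge4.$$

By (4.1), the first three summands contribute at most 3. So $f_6$ and $K\bar K$ share a summand. But $f_6\not\subset K\bar K$, since (4.1) does not contain $P$. Thus $f_6$ is reducible. The two 6-box spaces have equal dimension, so it is reducible in both shadings.

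*Depth 7.* The new parts of the products of $A_1$ and $B$ with the generator evaluate to the single vertices $c$ and $b_2$. So the principal graphs agree with $\Gamma,\Gamma'$ through depth 7.

*Depth 8.* On the side of $\Gamma$, the new parts at $c$ and $b_2$ evaluate to $A_2+Z$ and $A_2+t_4^2$. On the other side they evaluate to $V_1+V_2$ and $Q_2+t_4^2$.

Both $c$ and $b_2$ are adjacent to $P$. Associativity therefore gives a vertex $Y$ at depth 8, on the side of $\Gamma$, with $Y$ adjacent to $c$ and $\bar Y$ adjacent to $b_2$. Since $d(Y)=d(\bar Y)$, both evaluate to $A_2$, and both new parts split.

Suppose $Y\not\cong\bar Y$. Then the cell with corners $P,c,b_2,Y$ is a $1\times1$ block in both directions of the subfactor's own connection. As in [MPPS12, Proposition 4.12], this forces $d(P)d(Y)=d(c)d(b_2)$. But $d(P)d(A_2)=d(c)^2$ and $d(c)\ne d(b_2)$.

So $Y\cong\bar Y$, and the principal graph agrees with $\Gamma$ through depth 8.

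*The remaining depths.* The connection shows that $\Gamma$ and $\Gamma'$ have equally many loops at $*$ of each length. Evaluation is bijective on 8-boxes of one shading, so it is bijective for the other. Hence the dual principal graph agrees with $\Gamma'$ through depth 8.

Past depth 7, $\Gamma'$ does not branch, so each subsequent new part evaluates to one vertex or to zero. The dual principal graph is therefore $\Gamma'$. Counting loops again, the principal graph is $\Gamma$.

Finally, the $\sigma$-antisymmetric part of $\Gamma$ contains a path with seven vertices as a component. This gives an eigenvalue with $\lambda^2=2+r$. Here $z=1/\varepsilon$, so the bound in Theorem 1.2(3) is also $2+r$. □

## A Proof of Lemma 4.2

### A.1 The reflection $o$

Use a coordinate $\alpha$ at $t_4^i$, $\beta$ at $Q_i$, $v_i$ at $V_i$, and $\zeta=(x,y)$ at $P$. Their squared norms are respectively
$$|\alpha|^2/r,\qquad p|\beta|^2/r,\qquad |v_i|^2/2,\qquad \varepsilon|x|^2+p|y|^2.$$

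Let $U=1$ at $\bar t_3^{\,i}$ and $U=-1$ at $\bar e_i$. At $\bar b_1$ and $\bar c$, define $U$ by the following eigenspaces, which are orthogonal complements of each other. The formula for $v_2$ is obtained from that for $v_1$ by replacing $j$ with $-j$.

| | eigenvalue $+1$ | eigenvalue $-1$ |
|---|---|---|
| $\bar b_1$ | $\alpha=x-py/\varepsilon,\ \ \beta=x-y/\varepsilon$ | $\alpha=x+py,\ \ \beta=-x-y$ |
| $\bar c$ | $v_1=(\varepsilon+rj)x+pjy/\varepsilon$ | $v_1=-x-\xi y$ |

Put
$$M=\begin{pmatrix}p&2p\\2\varepsilon&-p\end{pmatrix},\qquad N(v_1,v_2;\zeta)=\big(-\varepsilon(1-2j)v_2,\,-\varepsilon(1+2j)v_1;\,M\zeta\big).$$
After division by $\sqrt{p\varepsilon^3}$, both are unitary involutions.

At $b_2$ and $\bar b_2$ we always use $M\zeta/\sqrt{p\varepsilon^3}$ as the coordinate on $P$. We define $U$ at $\bar b_2$ by the same equations as at $\bar b_1$.

The identity $(1,\bar\xi)M=-\varepsilon(1+2j)(1,\xi)$ shows that $N$ preserves the eigenspaces at $\bar c$. Hence $\sigma o\cong o$. The signs at $\bar e_i$ show that $o\not\cong-o$.

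The component at $P$ of an endomorphism of $o$ has $x+py$, $x+y$ and $x+\xi y$ as left eigenvectors. So it is scalar, and it follows that $o$ is simple. We verify $\operatorname{tr}_\Phi U=0$ at the end of §A.3.

### A.2 Transport to $oX$

We use these coordinates on $oX$, where $\theta=\sqrt{p\varepsilon}/s$.

- At $t_3^i$, the coordinate $f$ stands for $f\sqrt{\varepsilon^3/14}$.
- At $b_i$ we use $(\alpha,\beta;\zeta)$ unchanged.
- At $c$, the symbol $(v_1,v_2;\zeta)$ stands for $\theta(\sqrt p\,v_1,\sqrt p\,v_2;s\zeta)$.
- At $e_i$, the coordinate $w_i$ stands for $\theta\sqrt{p/s}\,w_i$.

Put $h=\mathrm i\sqrt{1+2r}$. Up to a positive factor in each output component, $W$ gives the following maps $\Phi(oX)_{a'}\to((\Phi o)X)_{a'}$.

| $a'$ | input | output |
|---|---|---|
| $t_4^i$ | $f,\ (\alpha,\beta;\zeta)$ | $\bar t_3^{\,i}$: $14\alpha-f$; $\ \bar b_i$: $(f+\alpha/\varepsilon^3,\beta;\zeta)$ |
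| $A_1$ | $(\alpha,\beta;\zeta),\ (v_1,v_2;\zeta')$ | $\bar b_1$: $(-\alpha,\beta;p\zeta'/r-\zeta/s)$; $\ \bar c$: $(\xi v_1,\bar\xi v_2;\zeta+\zeta')$ |
| $B$ | $(\alpha,\beta;\zeta),\ (\alpha',\beta';\zeta')$ | $\bar b_1$: $\big(\alpha,\beta;(h\varepsilon^{-2}M\zeta'-\zeta)/\sqrt8\big)$; $\ \bar b_2$: symmetrically |
| $Z$ | $(v_1,v_2;\zeta),\ w_1,w_2$ | $\bar c$: $(v_1+w_1,v_2+w_2;s\zeta)$; $\ \bar e_i$: $sv_i-w_i$ |

The map at $A_2$ is that at $A_1$ once the normalized $N$ has been applied at $c$ and $\bar c$.

An input is a $\pm1$ eigenvector of $U\otimes1$ exactly when every output component lies in the corresponding eigenspace of §A.1. All vectors below have $v_2=\bar v_1$ and $w_2=\bar w_1$, so we record only $v_1$ and $w_1$.

### A.3 The summand $\kappa_3$

Take the whole line at $t_3^1$, and the lines spanned by
$$\mathbf b_1=(-1,\varepsilon;1,-s),\qquad \mathbf b_2=(\varepsilon^2,\varepsilon;3,r),\qquad \mathbf c=(s;-1,0).$$
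In the coordinates for $A_2$, the last line is spanned by $\mathbf c'=-N\mathbf c=(s\varepsilon(1-2j);p,2\varepsilon)$.

At $t_2^1$ the operator $U\otimes1$ is $+1$. At the other vertices, the following table gives a basis of eigenvectors. The unlisted output at $\bar t_3^{\,1}$ vanishes in the second row, as it must.

| $a'$ | sign | input | outputs at $\bar b_i$, $\bar c$ |
|---|---|---|---|
| $t_4^1$ | $+$ | $\mathbf b_1$, $f=8r-4$ | $(3\varepsilon,\varepsilon;1,-s)$ |
| $t_4^1$ | $-$ | $\mathbf b_1$, $f=-14$ | $(-\varepsilon^3,\varepsilon;1,-s)$ |
| $t_4^2$ | $+$ | $\mathbf b_2$ | $(1/\varepsilon,\varepsilon;3,r)$ |
| $A_1$ | $+$ | $\mathbf b_1-\mathbf c$ | $(1,\varepsilon;2r,1)$, $(-s\xi;2,-s)$ |
| $A_1$ | $-$ | $\mathbf b_1+\mathbf c$ | $(1,\varepsilon;-s,1)$, $(s\xi;0,-s)$ |
| $A_2$ | $+$ | $\mathbf b_2+\mathbf c'/\varepsilon$ | $(-\varepsilon^2,\varepsilon;2\varepsilon,\varepsilon^2)$, $(s^2+\varepsilon\delta^2j;2\varepsilon,s)$ |
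| $A_2$ | $-$ | $\mathbf b_2-\mathbf c'/(p\varepsilon^2)$ | $(-\varepsilon^2,\varepsilon;-r,-1)$, $\frac1p(-2\varepsilon-\delta^2j;2rp,\delta^2)$ |
| $B$ | $+$ | $\mathbf b_1+\frac\varepsilon h\mathbf b_2$ | $(-1,\varepsilon;s,\varepsilon)$, $\frac\varepsilon h(\varepsilon^2,\varepsilon;r,-\varepsilon)$ |
| $B$ | $-$ | $\mathbf b_1+\frac h\varepsilon\mathbf b_2$ | $(-1,\varepsilon;-2r,1/\varepsilon)$, $\frac h\varepsilon(\varepsilon^2,\varepsilon;-2\varepsilon,\varepsilon)$ |
| $Z$ | $-$ | $\mathbf c$ | $(s;-s,0)$ |

So this subspace $\kappa_3$ is invariant.

If a $2\times2$ involution has $\pm1$ eigenvectors $(1,\lambda_\pm)$, its first diagonal entry is $(\lambda_-+\lambda_+)/(\lambda_--\lambda_+)$, and the second is its negative. The diagonal entries for $\kappa_3$, multiplied by $d(a')$, are therefore as follows.

- At $t_3^1$: $p$ from $t_2^1$, and $-p$ from $t_4^1$.
- At $b_1$: $p,\,0,\,-p$ from $t_4^1,A_1,B$.
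- At $b_2$: $\varepsilon^3,\,-d(Z),\,p$ from $t_4^2,A_2,B$.
- At $c$: $0,\,d(Z),\,-d(Z)$ from $A_1,A_2,Z$.

Each list sums to zero, so $\operatorname{tr}_\Phi(U)\otimes1$ annihilates $\kappa_3$. The components of $\mathbf b_1,\mathbf b_2,\mathbf c$ span every graded piece of $o$. Hence $\operatorname{tr}_\Phi U=0$, and $o$ and $\kappa_3$ are reflections.

### A.4 The summand $\mu$

Take the whole lines at $e_1$ and $e_2$. At each $b_i$ and at $c$, take the planes spanned by
$$\mathbf b^+=(\varepsilon^2,-1;-r,-1),\qquad \mathbf b^-=(0,-s;p,-1),$$
$$\mathbf c^+=(rj;0,1),\qquad \mathbf c^-=(s+rj;p/\varepsilon,-1/\varepsilon).$$

Define a graded map $J$ on this subspace $\mu$, with $J^2=-\varepsilon$, as follows.

- At $b_1$ it sends $\mathbf b^+\mapsto\mathbf b^-$, and at $b_2$ it sends $\mathbf b^+\mapsto-\mathbf b^-$.
- At $c$ it sends $\mathbf c^+\mapsto\mathbf c^-$.
- At $e_1$ and $e_2$ it is multiplication by $j$ and $-j$.

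We have $N\mathbf c^+=-\varepsilon\mathbf c^++2\varepsilon\mathbf c^-$ and $N\mathbf c^-=2\varepsilon^2\mathbf c^++\varepsilon\mathbf c^-$. So $\sigma$ preserves $\mu$ and anticommutes with $J$. It is therefore enough to treat the vertices $t_4^1,A_1,B,Z$.

In each row of the next table, the input $\psi$ has eigenvalue $+1$ and $J\psi$ has eigenvalue $-1$. The unlisted outputs at $\bar t_3^{\,1}$ and $\bar e_i$ vanish whenever the sign requires it. In the row for $B$, put $g=\pm h$ and $\mathbf b=2\mathbf b^++(g-3+r)\mathbf b^-$. There the output at $\bar b_2$ is the listed one up to sign.

| $a'$ | $\psi$ | outputs of $\psi$ | outputs of $J\psi$ |
|---|---|---|---|
| $t_4^1$ | $\mathbf b^+$ | $(1/\varepsilon,-1;-r,-1)$ | $(0,-s;p,-1)$ |
| $A_1$ | $\mathbf b^++\mathbf c^+$ | $(-\varepsilon^2,-1;1/\varepsilon,s)$, $(-s-2j;-r,0)$ | $(0,-s;p,-1)$, $r(j-\varepsilon^2;p,-1)$ |
| $A_1$ | $p\mathbf b^--2\varepsilon\mathbf c^+-\varepsilon\mathbf c^-$ | $-p(0,s;p,\varepsilon)$, $(\varepsilon ps+rpj;ps,-r\varepsilon^2)$ | $\varepsilon p(\varepsilon^2,1;-3,2)$, $\varepsilon(r\varepsilon^2-r\delta^2j;4-r,r\delta^2)$ |
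| $B$ | $(\mathbf b,\pm\mathbf b)$ | $(2\varepsilon^2,s-sg;1-pg,-\varepsilon^2-\varepsilon g)$ | $(11+8r-\varepsilon^3g,\varepsilon g-\varepsilon p;3\varepsilon+g,s-sg)$ |
| $Z$ | $\mathbf c^+$, $w_1=2\varepsilon j$ | $(rpj;0,s)$ | $r(j-\varepsilon^2;p,-1)$ |
| $Z$ | $\mathbf c^-$, $w_1=s(s+rj)$ | $(ps+rpj;rp,-r)$ | $r\varepsilon^2(\xi;0,-1)$ |

At each vertex, the vectors $\psi$ and $J\psi$ form a basis of $\Phi\mu$. So $\mu$ is invariant, and $\Phi J$ anticommutes with its unitary. Thus $J$ is an isomorphism $\mu\to-\mu$. □
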